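\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathcal J}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SLE}{\operatorname{SLE}}
\renewcommand{\Re}{\operatorname{Re}}

\title{SLE loops as Gibbs measures of the Loewner energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The SLE loop measure is expected to be the Gibbs measure of the Loewner energy. We prove this for all sufficiently small $\kappa$, as a limit theorem for finite-dimensional integrals. Prescribe $n$ values of the conformal welding, and weight the Weil--Petersson volume of these data by $e^{-\beta I}$, where $I$ is the least energy of a loop realizing them. The minimizing loop then converges in law, in the uniform topology, to the $\SLE_\kappa$ loop with $\beta=1/\kappa+13/24+\kappa/16$. The same holds for $n$ Laurent coefficients and Lebesgue measure, with $\beta=1/\kappa-13/24+\kappa/16$.
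\end{abstract}

\section{Introduction}

Loewner \cite{Loe} described a simple curve by a real driving function, and Schramm \cite{Sch} obtained the random curves $\SLE_\kappa$ by letting this function be a Brownian motion of speed $\kappa$. The Dirichlet energy of the driving function is called the Loewner energy. Rohde and Wang \cite{RW} extended it from chords to loops and proved that the resulting energy $I(\g)$ does not depend on a root. Their proof recovers $I$ as a limit of minimal energies under finitely many constraints. Wang \cite{W2} then identified $I$ with the K\"ahler potential of the Weil--Petersson metric found by Takhtajan and Teo \cite{TT}. On the random side, Zhan \cite{Zhan} constructed the M\"obius invariant $\SLE_\kappa$ loop measure $\mu_\kappa$.

The expected explanation for the link between SLE and K\"ahler geometry is that $\mu_\kappa$ is the Gibbs measure of $I$. In terms of the central charge $c=13-24/\kappa-3\kappa/2$, one would like to write
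\begin{equation}\label{eq_formal}
d\mu_\kappa\ \text{``=''}\ e^{(c-26)I/24}\,d\vol_{\rm WP}\ \text{``=''}\ e^{cI/24}\,d\vol_{\rm flat},
\end{equation}
see \cite{AM,KS,BJ1,BJ2}. Neither volume exists, and almost every SLE loop has infinite energy. Several formal consequences of \eqref{eq_formal} are nevertheless known. The energy governs the large deviations of SLE as $\kappa\to0$ \cite{W1}, and $cI/24$ is an Onsager--Machlup functional of $\mu_\kappa$ \cite{CW}. The loop measure and its welding satisfy the predicted integration by parts and quasi-invariance properties \cite{BJ1,GQW,BJ2,FS}.

These results start from SLE and find the energy in it. In this paper we start from the energy, replace the two volumes by finite-dimensional ones, and obtain SLE in the limit. The model for such a statement is the theorem of Andersson and Driver \cite{AD}, which obtains Wiener measure on a manifold from the energy of piecewise geodesic paths.

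\medskip
\noindent{\bf Conventions:} A \emph{loop} is a Jordan curve $\g\subset\C$, and $\Omega$ is its interior. Let $\J$ be the set of loops whose exterior is the image of $\{|z|>1\}$ under a conformal map of the form
\[
F(z)=z+b_1z^{-1}+b_2z^{-2}+\cdots .
\]
We give $\J$ the metric of uniform convergence of $F$ on the unit circle $S^1$. Every loop can be written uniquely as $z_0+R\g$ with $z_0\in\C$, $R>0$ and $\g\in\J$. For a probability measure $P$ on $\J$, let $\mu_P$ be the image of $d^2z_0\otimes R^{-3}dR\otimes P$ under this parametrization. We call $P$ the \emph{normalized $\SLE_\kappa$ loop} if $\mu_P$ is a constant multiple of $\mu_\kappa$. There is at most one such $P$.

\medskip
We consider two schemes for recording finitely many data of a loop. Each consists of a space $X_n$, a volume $\vol_n$ on it, and a map $\pi_n:\J\to X_n$, for $n\ge4$.
\begin{itemize}
\item[(W)] \emph{Welding.} Let $h:\D\to\Omega$ be conformal, let $\varphi=h^{-1}\circ F|_{S^1}$ be the welding, and put $y_j=\varphi(e^{2\pi ij/n})$. The space $X_n$ is the Teichm\"uller space of ideal $n$-gons, that is, of cyclically ordered $n$-tuples in $S^1$ modulo automorphisms of $\D$. The class of $(y_1,\dots,y_n)$ is $\pi_n(\g)$. The volume is Lebesgue measure in shear coordinates. For odd $n$ this is a multiple of the volume of the Weil--Petersson symplectic form, see \cite{FG}.
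\item[(C)] \emph{Coefficients.} Here $X_n=\C^n$ with Lebesgue measure, and $\pi_n(\g)=(b_1,\dots,b_n)$.
\end{itemize}
In either scheme, for $\beta>0$, define
\[
I_n(x)=\inf\{I(\g):\pi_n(\g)=x\},\qquad dQ_n=Z_n^{-1}e^{-\beta I_n}\,d\vol_n ,
\]
where $Z_n$ makes $Q_n$ a probability measure. Let $\Gamma_n(x)$ be any Borel choice of a minimizer, and let $P_n$ be the law of $\Gamma_n(x)$ under $Q_n$. The minimization problem in (W) was studied in \cite{W4}. Our main result is the following.

\begin{theorem}\label{thm_main}
There is $\kappa_0>0$ with the following property. Let $0<\kappa\le\kappa_0$ and
\[
\beta=\frac{26-c}{24}=\frac1\kappa+\frac{13}{24}+\frac\kappa{16}\ \text{ in (W)},\qquad
\beta=-\frac{c}{24}=\frac1\kappa-\frac{13}{24}+\frac\kappa{16}\ \text{ in (C)}.
\]
Then $P_n$ converges weakly in $\J$, as $n\to\infty$, to the normalized $\SLE_\kappa$ loop.
\end{theorem}

Thus both formulas in \eqref{eq_formal} hold with their exact constants. The parameter $\kappa$ is fixed, $\beta$ does not depend on $n$, and no counterterm is added to the energy. We do not reach all $\kappa\le4$, and $\kappa_0$ is not explicit (see Section~\ref{sec_comments}).

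The main difficulty is to show that the random loops do not degenerate. The limit has infinite energy, so the compactness of the sets $\{I\le L\}$ is of no help. Our second result provides the substitute. Recall that $\Omega$ is a H\"older domain if the conformal maps $\D\to\Omega$ are H\"older continuous.

\begin{theorem}\label{thm_tight}
There is $\beta_0$ such that for $\beta\ge\beta_0$, in both schemes, the sequence $(P_n)$ is tight in $\J$. Every subsequential limit is carried by loops whose interior is a H\"older domain.
\end{theorem}

Let us describe the proofs. Theorem~\ref{thm_tight} is proved by an energy--entropy argument in the spirit of Peierls \cite{Pei}. Wherever the Schwarzian derivative of the Riemann map of $\Omega$ is not small, a local quasiconformal surgery lowers the energy by a fixed amount. This is a localized, discrete version of the gradient descent of \cite{BBVW}. The surgeries act on $X_n$ with Jacobians bounded independently of $n$. A Riccati inequality along hyperbolic geodesics shows that a nearly degenerate loop admits a long sequence of surgeries, which can be described with a bounded amount of information per surgery. For large $\beta$ such loops are therefore unlikely.

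To identify the limit, we note that a deformed minimizer is a competitor for the deformed data. This gives an inequality between measures which survives in the limit, and whose derivative is an integration by parts formula. We need no uniqueness or regularity of minimizers. The idea that such formulas determine all moments of the Taylor coefficients is due to Chavez and Pickrell \cite{CP} and to Baverez and Jego \cite{BJ1}. The shift from $c$ to $26-c$ for SLE weldings was established in \cite{BJ2}. We include short proofs of the versions that we use.

In Section~\ref{sec_gibbs} we recall the known results on which we rely, and deduce Theorem~\ref{thm_main} from Theorem~\ref{thm_tight}. Section~\ref{sec_tight} proves Theorem~\ref{thm_tight} and makes no use of SLE. Section~\ref{sec_comments} contains some comments.

\section{Gibbs measures and the SLE loop}\label{sec_gibbs}

\subsection{Loewner energy and conformal restriction}

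The energy is nonnegative, M\"obius invariant, and finite on smooth loops. It is lower semicontinuous, and loops of bounded energy are uniform quasicircles \cite[Prop.~2.9, Prop.~2.10, Lem.~2.12]{RW}. Hence $\{\g\in\J:I(\g)\le L\}$ is compact. We will often use Rad\'o's theorem \cite[Thm.~2.11]{Pom}: if parametrized Jordan curves converge uniformly to a Jordan curve, then the normalized conformal maps onto either side converge uniformly up to the boundary.

Let $S_\Omega$ be the Schwarzian derivative of any conformal map $\Omega\to\D$. The \emph{principal solution} for a compactly supported Beltrami coefficient is the quasiconformal map with this coefficient which is $w+O(1/w)$ at infinity.

\begin{theorem}[\cite{TT,SW}]\label{thm_var}
Let $I(\g)<\infty$, let $\sigma\in L^\infty$ have compact support in $\Omega$, and let $\Phi_t$ be the principal solution for $t\sigma$. Then $I(\Phi_t\g)<\infty$ and
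\begin{equation}\label{eq_var}
\frac d{dt}I(\Phi_t\g)=-\frac4\pi\Re\int\sigma\,(S_{\Phi_t(\Omega)}\circ\Phi_t)\,(\partial\Phi_t)^2\,d^2w .
\end{equation}
\end{theorem}

The references state the formula at $t=0$, and the general case follows by restarting at time $t$. In particular the energy is locally Lipschitz in a Beltrami coefficient with fixed compact support in $\Omega$. So the formula at $t=0$ also holds for such coefficients of the form $t\sigma+O(t^2)$.

For disjoint non-polar compact sets $K,B\subset\hat\C$, let $\Lambda^*(K,B)\in\mathbb R$ be the normalized mass of Brownian loops hitting both \cite{FL}. It is symmetric. For $B\subset B'$, the difference $\Lambda^*(K,B')-\Lambda^*(K,B)$ is the mass of Brownian loops which hit $K$ and $B'$ and avoid $B$.

\begin{theorem}[{\cite[Thm.~4.1]{W3}, \cite{CW}}]\label{thm_cocycle}
If $I(\g)<\infty$ and $\Phi$ is conformal on an annular neighborhood $A$ of $\g$, then
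\[
I(\Phi\g)-I(\g)=12\Lambda^*(\g,A^c)-12\Lambda^*(\Phi\g,\Phi(A)^c).
\]
\end{theorem}

\begin{theorem}[{\cite{Zhan}, see also \cite[Sec.~1]{BJ1}}]\label{thm_zhan}
Let $0<\kappa\le4$. The measure $\mu_\kappa$ is M\"obius invariant. It gives finite positive mass to the loops around $0$ whose conformal radius at $0$ lies in $[1,2]$. For simply connected hyperbolic domains $D\subset\hat\C$, the measures
$1_{\g\subset D}\,e^{c\Lambda^*(\g,D^c)/2}\,d\mu_\kappa$
are carried to one another by conformal maps.
\end{theorem}

We use this last property for one family of maps only. For a closed disc $B$ with center $\xi$ and radius $r$, and $|t\eps|\le1/2$, the \emph{Schiffer map} is
\begin{equation}\label{eq_schiffer}
\Phi_t(w)=\begin{cases}w+t\eps\,\overline{(w-\xi)},&w\in B,\\ w+t\eps r^2/(w-\xi),&w\notin B.\end{cases}
\end{equation}
It is the principal solution for $t\eps1_B$. On the set $U$ of loops with $B\subset\Omega$, define
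\[
\Delta_t(\g)=-\frac4\pi\Re\int_0^t\!\!\int_B\eps\,S_{\Phi_s(\Omega)}\circ\Phi_s\,d^2w\,ds .
\]
By the Carath\'eodory kernel theorem, $\Delta_t$ is continuous under uniform convergence of loops. By \eqref{eq_var} it equals $I(\Phi_t\g)-I(\g)$ when the energy is finite.

\begin{definition}
A measure $\mu$ on loops is \emph{$c$-subinvariant} if, for all Schiffer maps and all Borel $G\ge0$,
\begin{equation}\label{eq_sub}
\int_UG(\Phi_t\g)\,e^{c\Delta_t(\g)/24}\,d\mu\le\int G\,d\mu .
\end{equation}
\end{definition}

\begin{lemma}\label{lem_sle}
The measure $\mu_\kappa$ is $c$-subinvariant.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm_zhan} with $D=\hat\C\setminus B$, it suffices to show that
\[
\Delta_t(\g)=12\Lambda^*(\g,B)-12\Lambda^*(\Phi_t\g,\Phi_tB)\qquad\text{for }\g\in U.
\]
If $I(\g)<\infty$, apply Theorem~\ref{thm_cocycle} to $D$ minus a small closed disc around $\infty$. This disc contributes equally to the two terms, by conformal invariance of the Brownian loop measure in $D$.

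In general, approximate $\g$ by the analytic loops $\g_s=h(sS^1)$, where $h:\D\to\Omega$ is conformal and $s\uparrow1$. The difference $\Lambda^*(\g_s,B)-\Lambda^*(\g,B)$ is the mass of Brownian loops in $\Omega$ hitting $\g_s$ and $B$. It is finite and decreases to $0$. The same is true after applying $\Phi_t$, and $\Delta_t(\g_s)\to\Delta_t(\g)$.
\end{proof}

\subsection{The finite-dimensional measures}\label{sec_finite}

In both schemes $\pi_n$ is continuous. Since sublevel sets of $I$ are compact, $I_n$ is lower semicontinuous, and the set of minimizers is non-empty and compact whenever $I_n(x)<\infty$. A Borel choice $\Gamma_n$ therefore exists \cite[Thm.~28.8]{Kec}.

We have $Z_n>0$ because smooth loops realize all data in (W) and all small data in (C). In (C), the area theorem shows that $\{I_n<\infty\}$ is bounded, so $Z_n<\infty$. In (W), finiteness of $Z_n$ is Lemma~\ref{lem_Z} below.

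We need a more symmetric description of the volume in (W). With indices modulo $n$, the measure
\begin{equation}\label{eq_PT}
\prod_{j=1}^n\frac{|dy_j|}{|y_{j+1}-y_j|}
\end{equation}
is M\"obius invariant, and $\vol_n$ is its quotient by Haar measure. Concretely, fix the positions of any three vertices, omit their differentials in \eqref{eq_PT}, and multiply by their three mutual distances. To recognize the shears, send $y_n$ to $\infty$ and the other vertices to $0=t_1<1=t_2<\dots<t_{n-1}$. The result is Lebesgue measure in the variables $\log\big((t_{j+2}-t_{j+1})/(t_{j+1}-t_j)\big)$.

For an analytic diffeomorphism $\psi$ of $S^1$, put
\[
R_\psi(y,y')=\frac{|\psi'(y)\psi'(y')|^{1/2}\,|y-y'|}{|\psi(y)-\psi(y')|}.
\]
Applying $\psi$ to all vertices has Jacobian $\prod_jR_\psi(y_j,y_{j+1})$ with respect to \eqref{eq_PT}. The function $\log R_\psi$ is smooth and symmetric, and it vanishes on the diagonal. Hence
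\begin{equation}\label{eq_R}
|\log R_\psi(y,y')|\le C_\psi|y-y'|^2 .
\end{equation}
Also, $R_{m\circ\psi\circ m^{-1}}(my,my')=R_\psi(y,y')$ for every automorphism $m$ of $\D$.

\subsection{Ward identities}

Let $\mathcal S$ be the compact class of univalent functions $f(z)=z+a_2z^2+a_3z^3+\cdots$ on $\D$. By a polynomial we mean a polynomial in the $a_j$ and $\bar a_j$. Following Kirillov \cite{Kir}, let $E_k$ be the derivations which annihilate the $\bar a_j$ and act on the coefficients of $f$ by
\begin{gather*}
E_kf=z^{k+1}f'\quad(k\ge1),\qquad E_{-1}f=f'-1-2a_2f,\\
E_{-2}f=\frac{f'}z-\frac1f-3a_2-(4a_3-a_2^2)f .
\end{gather*}
For $k=1,2$, put $K_k=E_{-k}-\bar E_k$.

\begin{definition}
A finite measure $\nu$ on $\mathcal S$ satisfies the \emph{Ward identities with parameter $\ell$} if it is invariant under the rotations $f(z)\mapsto e^{-i\alpha}f(e^{i\alpha}z)$ and, for all polynomials $g$ and $k=1,2$,
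\begin{equation}\label{eq_ward}
\int(K_kg+d_kg)\,d\nu=0,\qquad d_1=2a_2,\quad d_2=4a_3-a_2^2+\frac\ell2(a_3-a_2^2).
\end{equation}
\end{definition}

\begin{lemma}\label{lem_unique}
For each $\ell$, at most one probability measure satisfies the Ward identities.
\end{lemma}

\begin{proof}
Give $a_j$ the weight $j-1$, and let $\mathcal P_m$ be the finite-dimensional space of holomorphic polynomials of weight $m$. By rotation invariance these spaces are mutually orthogonal for $\langle p,q\rangle=\int p\bar q\,d\nu$. The operator $E_k$ lowers the weight by $k$, and $A_k=E_{-k}+d_k$ raises it by $k$. With $g=p\bar q$, \eqref{eq_ward} reads
\begin{equation}\label{eq_adj}
\langle A_kp,q\rangle=\langle p,E_kq\rangle,\qquad k=1,2.
\end{equation}

A holomorphic polynomial annihilated by $E_1$ and $E_2$ is annihilated by all $E_k$, $k\ge1$, as one sees by taking commutators. It is then constant, because $E_k$ is $\partial/\partial a_{k+1}$ plus derivatives in variables of higher index.

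We claim that for $m\ge1$ the form is non-degenerate on $\mathcal P_m$, and that $\mathcal P_m=A_1\mathcal P_{m-1}+A_2\mathcal P_{m-2}$. Suppose that $q\in\mathcal P_m$ is orthogonal to this sum. By \eqref{eq_adj} and induction, $E_1q=E_2q=0$, so $q=0$. This proves both assertions. Now \eqref{eq_adj} determines all $\langle p,q\rangle$ recursively, and the Stone--Weierstrass theorem concludes the proof.
\end{proof}

The fields $K_k$ come from a classical variational formula \cite{DS}. Let $\Phi_t$ be a smooth family of quasiconformal maps, conformal near $\g$, with $\Phi_0$ the identity. Let $h_t:\D\to\Phi_t(\Omega)$ be conformal and smoothly normalized, and write $h=h_0$. Then $\psi_t=h_t^{-1}\circ\Phi_t\circ h$ extends conformally across $S^1$, and all these maps are differentiable in $t$ by \cite{AB}. At $t=0$ we get, near $S^1$,
\begin{equation}\label{eq_DS}
\dot h=V\circ h-h'u,\qquad V=\dot\Phi,\quad u=\dot\psi,
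\end{equation}
where $u$ is holomorphic near $S^1$ and tangent to it. If $h_t(0)=0$ for all $t$, then $V$ determines $\dot h$ up to an infinitesimal rotation of $\D$. Indeed, the difference of two possible fields $u$ is holomorphic in $\D$, vanishes at $0$, and is tangent to $S^1$.

Let $\mu$ be a measure on loops, invariant under complex affine maps. Restrict it to the loops around $0$, and choose $h:\D\to\Omega$ uniformly among the conformal maps with $h(0)=0$. Write $h=\lambda f$ with $\lambda\in\C^*$ and $f\in\mathcal S$. By invariance, the resulting measure has the form $M=\nu(df)\otimes|\lambda|^{-2}d^2\lambda$. We call $\nu$ the \emph{shape} of $\mu$. It is rotation invariant.

\begin{lemma}\label{lem_26}
If $\mu$ is affine invariant and $c$-subinvariant, and its shape is finite, then the shape satisfies the Ward identities with $\ell=26-c$.
\end{lemma}

\begin{proof}
Let $K_k$ act on $h=\lambda f$ with $\lambda$ fixed, and put $D=\lambda\partial_\lambda$. For $Y=K_1,K_2,D$, the real vector field $\eps Y+\bar\eps\bar Y$ has the form \eqref{eq_DS}, with $V(w)/\eps$ equal respectively to
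\[
-\lambda-2a_2w,\qquad-\lambda^2/w-3a_2\lambda-(4a_3-a_2^2)w,\qquad w .
\]
Consequently $V=\eps$ and $V=\eps/w$ correspond to
\[
L_1=-\lambda^{-1}(K_1+2a_2D),\qquad L_2=-\lambda^{-2}\big(K_2-3a_2K_1-(7a_2^2-4a_3)D\big).
\]

Let $\Phi_t$ be the translations with velocity $\eps$, or the Schiffer maps with velocity $\eps/w$ outside a small disc centered at $0$. Normalize $h_t$ by $h_t(0)=0$ and
$\arg h_t'(0)=\arg\lambda+t\operatorname{Im}(\eps L_k\lambda/\lambda)$. Then $\dot h=(\eps L_k+\bar\eps\bar L_k)h$. The quantity $L_k\lambda/\lambda$ does not change when $h$ is precomposed with a rotation. So the map $h\mapsto h_t$ preserves the uniform choice of rotation, and \eqref{eq_sub} holds for functions of $h$ and the measure $M$.

Take $G\ge0$ smooth, depending on $\lambda$ and finitely many $a_j$, with compact support in $\lambda\in\C^*$. By Koebe's theorem, $G$ is supported in $U$ if the disc is small. The left side of \eqref{eq_sub} is then maximal at $t=0$, so its derivative vanishes there. We may differentiate under the integral, since the difference quotients are bounded uniformly in $f\in\mathcal S$ by analytic dependence on the Beltrami coefficient \cite{AB}. We have
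$\dot\Delta=-4\Re(\eps S_\Omega(0))=24\Re\big(\eps\lambda^{-2}(a_3-a_2^2)\big)$.
Using translation invariance in the same way, we obtain
\[
\int L_1G\,dM=0,\qquad\int\Big(L_2G+\frac c2\lambda^{-2}(a_3-a_2^2)G\Big)dM=0 .
\]
By linearity these hold for complex $G$.

Insert $G=\lambda^k\chi(|\lambda|)g(f)$ in the $k$-th identity, with $\chi$ a bump function. Since $\int D\chi\,|\lambda|^{-2}d^2\lambda=0$, the first one gives \eqref{eq_ward} for $k=1$. The second gives
\[
\int\Big(K_2g-3a_2K_1g-2(7a_2^2-4a_3)g-\frac c2(a_3-a_2^2)g\Big)d\nu=0 .
\]
As $K_1a_2=3a_3-2a_2^2$, the case $k=1$ applied to $a_2g$ yields $\int a_2K_1g\,d\nu=-3\int a_3g\,d\nu$. After this substitution the coefficient of $g$ is
\[
17a_3-14a_2^2-\frac c2(a_3-a_2^2)=4a_3-a_2^2+\frac{26-c}2(a_3-a_2^2).\qedhere
\]
\end{proof}

\subsection{Identification of the limit}\label{sec_ident}

We now prove Theorem~\ref{thm_main}, assuming Theorem~\ref{thm_tight}. Choose $\kappa_0\le2$ so small that both values of $\beta$ are at least $\beta_0$ for $\kappa\le\kappa_0$. Let $P$ be the limit of $P_n$ along a subsequence.

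A \emph{frame} of a loop is a conformal map $h:\D\to\Omega$. The frames of a given loop carry the Haar measure $dh=|h'(0)|^{-2}\,d^2h(0)\,d\arg h'(0)$. Put $\hat P=P(d\g)\,dh$, and define $\hat P_n$ similarly. Let $\nu_P$ be the image of $|h'(0)|^2\hat P$ under
\[
(\g,h)\mapsto f=(h-h(0))/h'(0).
\]
It is rotation invariant, and it is finite because $\Omega$ has area at most $\pi$.

If $P$ is rotation invariant, then $\mu_P$ is affine invariant and its shape is a multiple of $\nu_P$. To see this, write the loops around $0$ as $R(\g-w)$ with $w\in\Omega$. In these variables $\mu_P$ is $P(d\g)\,d^2w\,dR/R$.

\begin{proposition}\label{prop_limit}
In both schemes, $P$ is rotation invariant and $\nu_P$ satisfies the Ward identities with $\ell=26-c$.
\end{proposition}

\begin{proof}[Proof for (C)]
Rotations preserve $I_n$ and $\vol_n$, hence the law of the coefficients, and the coefficients generate the Borel sets of $\J$. So $P$ is rotation invariant.

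Postcomposition of $F$ with a germ $w+O(1/w)$ adds to each $b_k$ a polynomial in the earlier coefficients. It thus induces a volume preserving bijection of $\C^n$. For a Schiffer map $\Phi_t$, denote this bijection by $x\mapsto x'$. If $\Gamma_n(x)\in U$, then $\Phi_t\Gamma_n(x)$ is a competitor for $x'$, so
\[
I_n(x')\le I_n(x)+\Delta_t(\Gamma_n(x)).
\]
Let $G\ge0$ be a bounded continuous function of $b_1,\dots,b_m$, and let $n\ge m$. Then
\[
\int_UG(\Phi_t\g)e^{-\beta\Delta_t}\,dP_n\le Z_n^{-1}\int G(x')e^{-\beta I_n(x')}\,d\vol_n(x)=\int G\,dP_n .
\]
The set $U$ is open, so the integrand on the left, extended by zero, is lower semicontinuous. The inequality therefore passes to $P$, and then to all Borel $G\ge0$ by a monotone class argument.

Conjugation by $w\mapsto z_0+Rw$ preserves the class of Schiffer maps and the function $\Delta_t$. Integrating over $z_0$ and $R$, we find that $\mu_P$ is $c$-subinvariant with $c=-24\beta$. Lemma~\ref{lem_26} applies.
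\end{proof}

\begin{proof}[Proof for (W)]
Fix $k\in\{1,2\}$ and $\eps\in\C$. Let $\psi_t$ be the flow on $\overline\D$ of a smooth vector field which vanishes near $0$ and equals $u=\bar\eps z^{1+k}-\eps z^{1-k}$ near $S^1$. Given $(\g,h)$, let $\Phi_t$ be the principal solution for the Beltrami coefficient of $\psi_t\circ h^{-1}$, extended by zero outside $\Omega$. Put
\[
(\g_t,h_t)=(\Phi_t\g,\ \Phi_t\circ h\circ\psi_t^{-1}).
\]
This is a continuous flow on framed loops, and it changes the welding $\varphi$ to $\psi_t\circ\varphi$.

Write $\lambda=h'(0)$. The field $V$ in \eqref{eq_DS} is holomorphic outside a compact subset of $\Omega$ and vanishes at infinity. By \eqref{eq_DS} it continues meromorphically to $\Omega$. Hence $V=0$ for $k=1$, and $V(w)=-\eps\lambda^2/(w-h(0))$ for $k=2$. Expanding \eqref{eq_DS} at $0$ gives
\begin{equation}\label{eq_flow}
\dot f=\eps E_{-k}f-\bar\eps E_kf,\qquad
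\frac{\dot\lambda}\lambda=\begin{cases}2\eps a_2,&k=1,\\ \eps(4a_3-a_2^2),&k=2.\end{cases}
\end{equation}
If $I(\g)<\infty$, then \eqref{eq_var} and Stokes' formula give $\dot I=-4\Re\operatorname{Res}_{h(0)}(VS_\Omega)$. So $I(\g_t)-I(\g)=\Theta_t$, where $\Theta_t=0$ for $k=1$ and
\begin{equation}\label{eq_theta}
\Theta_t=-24\Re\int_0^t\eps\,(a_3-a_2^2)(f_s)\,ds\qquad\text{for }k=2.
\end{equation}
These formulas define a continuous function $\Theta_t$ on all framed loops.

Each tuple $y$ determines a frame of its minimizer such that the welding $\varphi_y$ sends $e^{2\pi ij/n}$ to $y_j$. This identifies $\hat P_n$ with a multiple of $e^{-\beta I_n}$ times \eqref{eq_PT}. As before, $I_n(\psi_ty)\le I_n(y)+\Theta_t$. Changing variables, we get for $G\ge0$
\begin{equation}\label{eq_finite_n}
\int G(\varphi_{\psi_ty})\,e^{-\beta\Theta_t}\prod_jR_{\psi_t}(y_j,y_{j+1})\,d\hat P_n\le\int G(\varphi_y)\,d\hat P_n .
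\end{equation}

Take $G$ bounded and continuous for the uniform metric. Suppose that $G(\varphi)=0$ unless the images of the three cube roots of unity are $\eta$-separated, for some $\eta>0$. Then $\g\mapsto\int G(h^{-1}\circ F)\,dh$ is bounded and continuous, so the right side of \eqref{eq_finite_n} converges to $\int G\,d\hat P$.

On the left side, use Skorokhod's representation to make the loops converge almost surely, and label frames by the images of the cube roots of unity. For each label, Rad\'o's theorem shows that the frames converge and that $\varphi_y\to\varphi$ uniformly. In particular $\max_j|y_{j+1}-y_j|\to0$, so the product tends to $1$ by \eqref{eq_R}. The homeomorphisms $\varphi_{\psi_ty}$ and $\psi_t\circ\varphi_y$ agree at the $n$-th roots of unity, so by monotonicity both tend to $\psi_t\circ\varphi$. Fatou's lemma gives
\begin{equation}\label{eq_weld_sub}
\int G(\psi_t\circ\varphi)\,e^{-\beta\Theta_t}\,d\hat P\le\int G(\varphi)\,d\hat P .
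\end{equation}
Since $\eta$ is arbitrary, this extends to all Borel $G\ge0$.

Boundaries of H\"older domains are conformally removable \cite{JS}. On the set of such loops in $\J$, which has full measure and is preserved by the flow, the welding therefore determines $(\g,h)$. Hence \eqref{eq_weld_sub} holds for Borel functions of $(\g,h)$. The same limiting argument applies to the cyclic relabelling of vertices by $\lfloor n\alpha/2\pi\rfloor$ places, which preserves $I_n$ and \eqref{eq_PT}. It shows that $P$ is invariant under rotation by $\alpha$.

Finally take $G=|h'(0)|^2g(f)$, where $g$ is a polynomial which is nonnegative on $\mathcal S$. The left side of \eqref{eq_weld_sub} is finite and maximal at $t=0$. By \eqref{eq_flow} and \eqref{eq_theta}, the time derivatives of $g(f_t)$, $\log|\lambda_t|$ and $\Theta_t$ are polynomials in the coefficients of $f_t$, and so are bounded. Differentiating under the integral gives
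\[
2\Re\Big(\eps\int(K_kg+d_kg)\,d\nu_P\Big)=0\qquad\text{with }\ell=24\beta=26-c .
\]
As $\eps$ is arbitrary and such $g$ span all polynomials, \eqref{eq_ward} follows.
\end{proof}

By Theorem~\ref{thm_zhan} and Lemmas~\ref{lem_sle} and~\ref{lem_26}, the shape of $\mu_\kappa$ satisfies the same Ward identities. By Lemma~\ref{lem_unique}, $\mu_P$ is a multiple of $\mu_\kappa$ on the loops around $0$. Countably many translates of this set cover all loops, so $P$ is the normalized $\SLE_\kappa$ loop. This holds for every subsequential limit, which proves Theorem~\ref{thm_main}. \qed

\section{Proof of Theorem~\ref{thm_tight}}\label{sec_tight}

We first construct the surgeries (Section~\ref{sec_surgery}). We then show that loops which admit no long sequence of nearby surgeries form a precompact family (Section~\ref{sec_walks}). Both parts are deterministic. The counting argument is in Section~\ref{sec_count}.

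\subsection{Notations}

Throughout this section $C$ denotes an absolute constant, which may change from line to line. Let $\rho(w)$ be the conformal radius of $\Omega$ at $w$. Let $d$ be the distance for the hyperbolic metric $2|dw|/\rho$, and $[o,p]$ the geodesic segment between two points. Koebe's theorems give the following facts:
\begin{itemize}
\item $\rho(w)/4\le\operatorname{dist}(w,\g)\le\rho(w)$;
\item $\log\rho$ is $2$-Lipschitz for $d$;
\item $|o-w|\ge\rho(w)/5$ if $d(o,w)\ge1$.
\end{itemize}
A loop in $\J$ lies in $\{|w|\le2\}$, has diameter at least $1$, and satisfies $\rho\le1$.

Call $w\in\Omega$ \emph{curved} if $\rho(w)^2|S_\Omega(w)|\ge1/2$. By Nehari's bound $\rho^2|S_\Omega|\le6$ and Cauchy's estimate, $\rho^2|S_\Omega|$ is $C$-Lipschitz for $d$. Fix $\eta>0$ such that $\rho^2|S_\Omega|\ge1/4$ within distance $\eta$ of any curved point.

For $o,w,p\in\Omega$, define the M\"obius invariant quantities
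\begin{align*}
T(o,w)&=\max\Big(\log\frac{|o-w|^2}{\rho(o)\rho(w)},\,-4\Big),\\
N(o,w,p)&=\tfrac12\big(T(o,w)+T(w,p)-T(o,p)\big)+\log2 .
\end{align*}
The truncation at $-4$ is inactive when $d(o,w)\ge1$. Whenever it is inactive we have $|o-w|\ge\rho(w)/C$. It follows that $T$ and $N$ are $C$-Lipschitz in each variable. If $d(o,p)\ge1$, then
\begin{equation}\label{eq_N}
N(o,w,p)\ge\log\frac{2|w-o||w-p|}{|o-p|\,\rho(w)},
\end{equation}
with equality if also $d(w,o),d(w,p)\ge1$. For $w\in[o,p]$, a large value of $N$ means that the two ends of the geodesic nearly meet, as seen from $w$.

\subsection{Surgeries}\label{sec_surgery}

Let $\g\in\J$ have finite energy, and let $w$ be curved. We define a Beltrami differential $\sigma$ supported near $w$, specified by a discrete \emph{label}. In both schemes the label includes a number $\eps\in\{\pm1,\pm i\}$.

In (C), fix $K\ge16$ such that $|\xi-w|\le\rho(w)/K$ implies $d(\xi,w)\le\eta$. Choose $r\in2^\Z$ with $\rho(w)/2K<r\le\rho(w)/K$, and $\xi\in r(\Z+i\Z)$ with $|\xi-w|\le r$. The label is $(\xi,r,\eps)$, and $\sigma=\eps1_{B}$, where $B$ is the disc with center $\xi$ and radius $r$.

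In (W), the loop comes with a frame $h$. Fix a maximal $\eta$-separated set in the hyperbolic disc, and for each of its points $\xi$ an automorphism $m_\xi$ of $\D$ with $m_\xi(0)=\xi$. Fix also a nonzero smooth radial function $0\le\chi\le1$ with compact support in $\{|z|<1/2\}$. Choose $\xi$ within distance $\eta$ of $h^{-1}(w)$. The label is $(\xi,\eps)$, and $\sigma$ is the push-forward of the Beltrami differential $\eps\chi$ by $h\circ m_\xi$.

\begin{lemma}\label{lem_surgery}
There are absolute constants $t_0,\theta>0$ such that, for a suitable $\eps$, the principal solution $\Phi$ for $t_0\sigma$ has the following properties:
\begin{enumerate}
\item[(i)] $\Phi$ is a $2$-bi-Lipschitz homeomorphism of $\C$;
\item[(ii)] $I(\Phi\g)\le I(\g)-\theta$;
\item[(iii)] $\Phi:\Omega\to\Phi(\Omega)$ changes every hyperbolic distance by at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g:\D\to\Omega$ be a conformal map with $g(0)=\xi$ in (C), and let $g=h\circ m_\xi$ in (W). In both cases $\sigma$ is supported in $g(\{|z|\le1/2\})$. The statement is invariant under affine conjugation, so we may assume $g\in\mathcal S$.

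Let $\Phi_t$ be the principal solution for $t\sigma$. For small $t>0$ we have $\|D\Phi_t-\mathrm{Id}\|_\infty\le Ct$. In (C) this follows from \eqref{eq_schiffer}. In (W), $\sigma$ has bounded support and bounded $C^1$ norm, uniformly in $g\in\mathcal S$, so the Neumann series for the Beltrami equation converges in a H\"older norm \cite[Ch.~5]{AIM}. This gives (i).

By \eqref{eq_var} and the mean value property, the derivative of the energy at $t=0$ is $\Re(\eps\alpha)$, where
\[
\alpha=-4r^2S_\Omega(\xi)\ \text{ in (C)},\qquad\alpha=-\frac4\pi\,g'(0)^2S_\Omega(g(0))\int\chi\ \text{ in (W)}.
\]
In both cases $|\alpha|\ge1/C$. Choose $\eps$ with $\Re(\eps\alpha)\le-|\alpha|/2$.

To obtain (ii), it suffices to show that the right side of \eqref{eq_var} is continuous at $t=0$, uniformly over all the data. Suppose that $t_j\to0$ and $g_j\to g$ in $\mathcal S$. The corresponding maps $\Phi_{t_j}$ and their inverses tend to the identity. So both $g_j(\D)$ and its image under $\Phi_{t_j}$ tend to $g(\D)$ in the kernel sense, and both Schwarzians tend locally uniformly to $S_{g(\D)}$. Since $\partial\Phi_{t_j}\to1$ uniformly, the claim follows from the compactness of $\mathcal S$.

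For (iii), let $g_1:\D\to\Phi(\Omega)$ be conformal with $g_1(0)=\Phi(g(0))$. The map $g_1^{-1}\circ\Phi\circ g$ is a $4$-quasiconformal self-map of $\D$ fixing $0$. By reflection it is conformal on $\{1/2<|z|<2\}$. Such maps form a compact family, so they are uniformly bi-Lipschitz on $\{2/3\le|z|\le1\}$. The formula
\[
\sinh^2\frac{d(z,z')}2=\frac{|z-z'|^2}{(1-|z|^2)(1-|z'|^2)}
\]
gives (iii) for points of this annulus. The remaining disc and its image have bounded hyperbolic diameter.
\end{proof}

We call $\Phi$ a \emph{surgery at $w$}. Note that $\Phi\g\in\J$.

In (W), let $\psi_\eps$ be the quasiconformal self-map of $\D$ with coefficient $t_0\eps\chi$ which fixes $0$ and $1$. It is analytic on $S^1$. Put $\psi=m_\xi\circ\psi_\eps\circ m_\xi^{-1}$, and give $\Phi\g$ the frame $\Phi\circ h\circ\psi^{-1}$. The welding then becomes $\psi\circ\varphi$.

Thus, in both schemes, the effect of a surgery on the recorded data depends only on its label.

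\begin{lemma}\label{lem_Z}
In (W), $Z_n<\infty$ for every $\beta>0$.
\end{lemma}

\begin{proof}
Start from a minimizer for $x$, and perform surgeries as long as there is a curved point. There are at most $I_n(x)/\theta$ of them. By \eqref{eq_R} and M\"obius invariance, each changes every logarithmic cross-ratio of the vertices by at most $C$.

The final loop has $\rho^2|S_\Omega|\le1/2$. By the Ahlfors--Weill theorem \cite[Ch.~II]{Leh} it is a quasicircle with an absolute constant, so its shears are bounded in terms of $n$. Hence all shears of $x$ are at most $C(n)+CI_n(x)$ in absolute value, and $e^{-\beta I_n}$ is integrable.
\end{proof}

\subsection{Walks that lower the energy}\label{sec_walks}

Consider pairs $(\g,w)$, where $\g\in\J$ has finite energy and $w\in\Omega$. In (W) the loop also carries a frame. A \emph{walk} is a finite sequence of operations of two kinds:
\begin{itemize}
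\item a \emph{step} moves $w$ by hyperbolic distance at most $1$;
\item if $w$ is curved, a \emph{surgery} at $w$ replaces $(\g,w)$ by $(\Phi\g,\Phi w)$.
\end{itemize}
A walk contains at most $I(\g)/\theta$ surgeries.

We will mark two further points $o,p$, which surgeries carry along. By Lemma~\ref{lem_surgery}, each operation changes $d$, $T$ and $N$, evaluated at any of the points $o,w,p$, by at most $C$. In the hyperbolic plane, the distance from $w$ to $[o,p]$ differs by at most $C$ from $\frac12(d(o,w)+d(w,p)-d(o,p))$. So if $w$ starts on $[o,p]$, then after $j\ge1$ operations it can return to the current segment $[o,p]$ in $Cj$ steps.

The following identity is our source of curved points.

\begin{lemma}\label{lem_riccati}
Let $H(t)$ be a unit speed geodesic arc avoiding $o$ and $p$, where $o=p$ is allowed. Put $v=(H-o)(H-p)/H'$ and $m=v'/v$. Then
\begin{equation}\label{eq_riccati}
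m'=\frac{1-m^2}2-q-\frac{(o-p)^2}{2v^2},\qquad\text{where }|q|=\tfrac14\,\rho(H)^2|S_\Omega(H)| .
\end{equation}
\end{lemma}

\begin{proof}
We have $H(t)=g(\tanh(t/2))$ for a conformal map $g:\D\to\Omega$. By the chain rule, its Schwarzian derivative is $\{H,t\}=-1/2+q$ with $|q|$ as stated.

Let $G$ be a primitive of $1/v$, so that $\{G,t\}=-m'-m^2/2$. If $o\neq p$, then $G$ is an affine function of $\log\big((H-o)/(H-p)\big)$. If $o=p$, it is a M\"obius function of $H$. In both cases $\{G,t\}=\{H,t\}+(o-p)^2/(2v^2)$.
\end{proof}

We will use that $|H'|=\rho(H)/2$, that $|q|<1/8$ at points which are not curved, and that $\Re(1-m^2)\ge1-(\Re m)^2$.

\begin{lemma}\label{lem_descent}
There is an absolute constant $N_0$ with the following property. If $w\in[o,p]$ and $N(o,w,p)\ge N_0$, then there is a walk from $(\g,w)$ with $k\ge1$ surgeries and at most $Ck$ steps, where
\[
N(o,w,p)\le N_0+Ck .
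\]
\end{lemma}

\begin{proof}
The function $N$ is Lipschitz in $w$, and it is negative at $w=o$ and at $w=p$. So we can choose $N_0\ge1$ such that $N\ge N_0$ forces $d(w,o),d(w,p)\ge5$.

Parametrize $[o,p]$ by $H$ with $H(0)=w$, and write $N(t)=N(o,H(t),p)$. Choose the orientation so that $N'(0)\ge0$. On $[0,4]$ we have $N(t)=\log|v/(o-p)|$ by \eqref{eq_N}. There are two cases.

Suppose first that $H[0,4]$ contains no curved point. As long as $N\ge1$, \eqref{eq_riccati} gives
\[
N''\ge\frac{1-N'^2}2-\frac18-\frac{e^{-2N}}2\ge\frac14-\frac{N'^2}2 .
\]
Thus $N''\ge1/8$ whenever $0\le N'\le1/2$. It follows that $N'(t)\ge t/8$ on $[0,4]$, and $N(4)\ge N(0)+1$. We move to $H(4)$ in four steps, and call this a \emph{climb}.

Otherwise we move to a curved point of $H[0,4]$, perform a surgery, and return to the new segment $[o,p]$. This takes at most $C$ steps and lowers $N$ by at most $C$.

Repeat this procedure until $N<N_0$. It terminates, because the number of surgeries is bounded and $N$ is bounded on each fixed segment. If there were $j$ climbs and $k$ surgeries, then the initial value satisfies $N(o,w,p)+j-Ck<N_0$. This gives $k\ge1$, the bound $j\le Ck$, and the stated inequality.
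\end{proof}

Call a walk \emph{efficient} if it has $k\ge1$ surgeries and at most $Ck$ steps, for a sufficiently large absolute constant $C$.

\begin{lemma}\label{lem_advance}
There is an absolute integer $L$ with the following property. Let $d(o,w)\ge1$, and let $H:[0,L]\to\Omega$ be the unit speed continuation of $[o,w]$ beyond $w$. Then either there is an efficient walk from $(\g,w)$, or
\[
T(o,H(L))\ge T(o,w)+L/4 .
\]
\end{lemma}

\begin{proof}
If $H[0,L]$ contains a curved point, we walk there and perform one surgery. Otherwise put $\tau(t)=\frac d{dt}T(o,H(t))$. We have $|\tau|\le C$, and \eqref{eq_riccati} with $p=o$ gives $\tau'\ge3/8-\tau^2/2$. In particular $\tau'\ge1/4$ whenever $|\tau|\le1/2$.

Let $L_1=4N_0+8$. If $\tau\ge-1/2$ somewhere on $[0,L_1]$, then $\tau\ge1/2$ on $[L_1+4,L]$. The desired inequality follows if $L$ is large enough.

If instead $\tau<-1/2$ on $[0,L_1]$, then $T(o,w)-T(o,H(L_1))\ge L_1/2$. So $N(o,w,H(L_1))\ge L_1/4-2=N_0$, and Lemma~\ref{lem_descent} provides an efficient walk.
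\end{proof}

The small absolute constant $\delta>0$ in the next definition is fixed in the proof of Proposition~\ref{prop_stable}.

\begin{definition}
Let $A\ge0$. The pair $(\g,w_0)$ is \emph{$A$-stable} if every walk from it with $k$ surgeries and $m$ steps satisfies $k\le A+\delta m$.
\end{definition}

\begin{proposition}\label{prop_stable}
There is an absolute constant $C_*\ge1$ such that every $A$-stable pair $(\g,w_0)$ satisfies
\begin{align}
N(o,w,p)&\le C_*(A+1)+d(w_0,w)&&\text{for all }o,p\in\Omega\text{ and }w\in[o,p],\label{eq_a}\\
T(w_0,p)&\ge d(w_0,p)/5-C_*(A+1)&&\text{for all }p\in\Omega.\label{eq_b}
\end{align}
\end{proposition}

\begin{proof}
In both cases we construct a walk from $(\g,w_0)$ with $k$ surgeries and at most $d_0+C(k+1)$ steps. Here $d_0=d(w_0,w)$ for \eqref{eq_a}, and $d_0=d(w_0,p)$ for \eqref{eq_b}. If $C\delta\le1/2$, stability then gives
\begin{equation}\label{eq_k}
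k\le2A+1+2\delta d_0 .
\end{equation}
None of the constants $C$ depends on $\delta$.

For \eqref{eq_a} we may assume $N(o,w,p)\ge N_0$. Walk from $w_0$ to $w$, and continue as in Lemma~\ref{lem_descent}. Since $N\le N_0+Ck$, \eqref{eq_k} gives \eqref{eq_a} for small $\delta$.

For \eqref{eq_b} we may assume $d_0>L+1$. Mark $o=w_0$ and $p$, and move $w$ to the point of $[o,p]$ at distance $1$ from $o$. As long as $d(w,p)>L$, Lemma~\ref{lem_advance} allows one of two actions:
\begin{itemize}
\item advance by $L$ along $[o,p]$, which raises $T(o,w)$ by at least $L/4$;
\item follow an efficient walk, and return to the nearest point of the new segment $[o,p]$ at distance at least $1$ from $o$ (or to $p$, if there is no such point).
\end{itemize}
An action of the second kind with $k'$ surgeries consists of at most $Ck'$ operations. The procedure terminates, because the number of surgeries is bounded and each advance lowers $d(w,p)$ by $L$.

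Suppose that there were $j$ advances and $k$ surgeries in total. Following $d(w,p)$ through the procedure gives $|jL-d_0|\le C(k+1)$, and hence the required bound on the number of steps. At the end we have $T(o,w)\ge jL/4-C(k+1)$ and $d(w,p)\le L$. The surgeries have changed $T(o,p)$ by at most $Ck$. So for the original loop,
\[
T(w_0,p)\ge d_0/4-C(k+1).
\]
Together with \eqref{eq_k}, this gives \eqref{eq_b} for small $\delta$.
\end{proof}

Given $(\g,w_0)$, choose $\zeta\in\C$ such that the M\"obius map
\[
M(w)=\frac{\rho(w_0)}{w-w_0}+\zeta
\]
takes $\g$ to a loop $\tilde\g\in\J$. It sends $\Omega$ to the exterior of $\tilde\g$. The point $\zeta=M(\infty)$ lies inside $\tilde\g$, and the conformal radius there is $\rho(w_0)$.

\begin{lemma}\label{lem_compact}
For fixed $A$, the loops $\tilde\g$ obtained from $A$-stable pairs form a relatively compact subset of $\J$. Their exterior maps are uniformly H\"older continuous up to $S^1$.
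\end{lemma}

\begin{proof}
Let $G$ be the exterior map of $\tilde\g$. If $M(p)=G(z)$ with $1<|z|<2$, then
\[
T(w_0,p)=-\log\big((|z|^2-1)|G'(z)|\big),\qquad d(w_0,p)=\log\frac{|z|+1}{|z|-1}.
\]
So \eqref{eq_b} gives $|G'(z)|\le C(A)(|z|-1)^{-4/5}$, and $G$ is uniformly H\"older with exponent $1/5$. Every sequence of such maps thus has a uniformly convergent subsequence. Its limit, again denoted by $G$, is univalent in $\{|z|>1\}$. It remains to see that it is injective on $S^1$.

Let $z_1\ne z_2$ be points of $S^1$, and let $z\neq\infty$ lie on the geodesic of $\{|z|>1\}\cup\{\infty\}$ which joins them. Apply \eqref{eq_N} and \eqref{eq_a} along this geodesic, let the endpoints tend to $z_1$ and $z_2$, and pass to the limit in the sequence. We obtain
\[
|G(z)-G(z_1)|\,|G(z)-G(z_2)|\le C(A,z)\,|G(z_1)-G(z_2)| .
\]
The left side is positive, so $G(z_1)\ne G(z_2)$.
\end{proof}

\subsection{Counting walks}\label{sec_count}

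We can now complete the proof of Theorem~\ref{thm_tight}. Sample $x$ from $Q_n$, and let $\g=\Gamma_n(x)$.

In (W), give $\g$ the frame $h$ for which the vertices with indices $0$, $\lfloor n/3\rfloor$, $\lfloor2n/3\rfloor$ are $1$, $e^{2\pi i/3}$, $e^{4\pi i/3}$. We consider walks from $w_0=h(0)$, and set $j=0$. In (C), we fix an integer $j\ge0$ and consider walks from all $w_0$ with $2^{-j-1}<\rho(w_0)\le2^{-j}$.

\begin{lemma}\label{lem_peierls}
There is an absolute constant $C_1$ such that the probability that one of these pairs $(\g,w_0)$ is not $A$-stable is at most
\[
4^j\sum_{k>A}e^{(C_1-\beta\theta)k}.
\]
\end{lemma}

\begin{proof}
We first count labels. Suppose that a surgery with a known label is followed by $m$ steps and another surgery. We claim that the new label belongs to a set of at most $e^{C(m+1)}$ elements which does not depend on the loop.

In (W), the map $\psi$ fixes $\xi$, so the new point $\xi$ is within distance $m+C$ of the old one. In (C), just after the first surgery we have $|w-\xi|\le2r$, and $\rho(w)$ is comparable to $r$. After $m$ steps, $\rho(w)$ has changed by a factor of at most $e^{2m}$, and $|w-\xi|\le Ce^{2m}r$. The claim follows in both cases. In the same way, there are at most $4^je^{C(m+1)}$ possibilities for the first label if it is preceded by $m$ steps.

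If the pair is not $A$-stable, some walk has $k>A$ surgeries and fewer than $k/\delta$ steps. The numbers of steps preceding the successive surgeries can be chosen in at most $2^{k+k/\delta}$ ways. So its sequence of labels belongs to a fixed list of at most $4^je^{Ck}$ sequences.

Each sequence of labels defines a bijection $\Psi$ of $X_n$. In (C) it preserves volume, as we saw in Section~\ref{sec_ident}. In (W) it applies a fixed composition of $k$ circle diffeomorphisms to the normalized tuple $y$. By Section~\ref{sec_finite}, the Jacobian of each of them is $\prod_iR_\psi(y_i,y_{i+1})$, divided by three values of $R_\psi$ which account for the three fixed vertices. Each $\psi$ is M\"obius conjugate to one of four maps, and the sides of a polygon inscribed in $S^1$ have total length at most $2\pi$. So \eqref{eq_R} shows that the Jacobian of $\Psi$ is at least $e^{-Ck}$, for every $n$.

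The final loop of the walk is a competitor for $\Psi(x)$. Hence $x$ belongs to
\[
E_\Psi=\{x:\ I_n(\Psi x)\le I_n(x)-\theta k<\infty\},
\]
and
\[
Q_n(E_\Psi)\le e^{-\beta\theta k}\,Z_n^{-1}\int e^{-\beta I_n(\Psi x)}\,d\vol_n(x)\le e^{(C-\beta\theta)k}.
\]
Summing over the list and over $k$ proves the lemma.
\end{proof}

Choose $\beta_0$ with $\beta_0\theta\ge C_1+4C_*$, and let $\beta\ge\beta_0$. We show that outside an event of probability $Ce^{-4A}$, the loop has a point $w_0$ such that
\begin{equation}\label{eq_good}
(\g,w_0)\text{ is $A'$-stable}\qquad\text{and}\qquad\rho(w_0)\ge1/A',
\end{equation}
where $A'$ depends only on $A$.

In (C), apply Lemma~\ref{lem_peierls} with $A+j/(2C_*)$ in place of $A$. The sum over $j$ of the exceptional probabilities is at most $2e^{-4A}\sum_j(4e^{-2})^j\le Ce^{-4A}$. Outside these events, choose $o,p\in\Omega$ with $|o-p|\ge1/2$ and $d(o,p)\ge1$. Choose $w_0\in[o,p]$ with $|w_0-o|=|w_0-p|$, and let $j$ be the index of $w_0$. By \eqref{eq_N} and \eqref{eq_a},
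\[
(j-2)\log2\le\log\frac1{4\rho(w_0)}\le N(o,w_0,p)\le C_*(A+1)+\frac j2 .
\]
So $j\le C(A+1)$, which gives \eqref{eq_good}.

In (W), Lemma~\ref{lem_peierls} shows that $(\g,h(0))$ is $A$-stable outside an event of probability $2e^{-4A}$. It remains to bound $\rho(w_0)$ from below on such pairs, uniformly in $n$.

Take any sequence of them. By Lemma~\ref{lem_compact} we may assume that the loops $\tilde\g$ converge in $\J$. The three distinguished vertices on $\tilde\g$ are images of three equally spaced points under its exterior map, so we may assume that they converge to distinct points. The conformal map $z\mapsto M(F(1/z))$ of $\D$ onto the interior of $\tilde\g$ sends three uniformly separated points of $S^1$ to these vertices. By Rad\'o's theorem, a subsequence of these maps converges to a conformal map. Their derivatives at $0$ are the numbers $\rho(w_0)$, which therefore cannot tend to $0$. This proves \eqref{eq_good}.

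Finally, consider a sequence of pairs satisfying \eqref{eq_good}. Along a subsequence, $\tilde\g$, $w_0$, $\rho(w_0)$ and $\zeta$ all converge. The limit of $\rho(w_0)$ is positive, so $\zeta$ stays away from $\tilde\g$. Hence the loops $\g=M^{-1}(\tilde\g)$ converge uniformly to a loop whose interior is a H\"older domain. By Rad\'o's theorem they converge in $\J$. So the closure of the set of loops satisfying \eqref{eq_good} is compact and consists of boundaries of H\"older domains. It has $P_n$-measure at least $1-Ce^{-4A}$ for all $n$, and Theorem~\ref{thm_tight} follows. \qed

\section{Comments}\label{sec_comments}

\subsection{The range of $\kappa$}

Smallness of $\kappa$ is used only in Section~\ref{sec_count}, where the gain $\beta\theta$ of a surgery has to exceed the cost of describing it. Section~\ref{sec_gibbs} applies to every $\beta\ge25/24$ in (W), that is $\kappa\le4$, and to every $\beta>0$ in (C), that is $\kappa<8/3$. For any such value, the conclusion of Theorem~\ref{thm_tight} would imply convergence to SLE. Our count loses a constant factor at each surgery, so it is not suited to finding the exact range.

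\subsection{The number 26}

The two values of $\beta$ in Theorem~\ref{thm_main} differ by $26/24$. In the limit, replacing the Weil--Petersson volume by the flat one thus has the same effect as multiplying by $e^{26I/24}$. This is what finite-dimensional K\"ahler geometry suggests. The Weil--Petersson metric is K\"ahler--Einstein, with the number $26$ in its Ricci curvature \cite{BR,TT}. The volume density of such a metric in holomorphic coordinates is the exponential of a multiple of a K\"ahler potential. Theorem~\ref{thm_main} gives this formal identity a meaning in terms of finite-dimensional integrals.

\end{document}
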